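\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{On Total Coloring with $\Delta+3$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a simple graph with maximum degree $\Delta$, we study how many colors are needed to color its vertices and edges so that adjacent or incident elements get different colors. The Total Coloring Conjecture asserts that $\Delta+2$ colors suffice. Its relaxation to $\Delta+3$ colors, the Weak Total Coloring Conjecture, has also remained open. For large $\Delta$, Molloy and Reed [Combinatorica '98] obtained the bound $\Delta+10^{26}$.

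We prove the Weak Total Coloring Conjecture for all sufficiently large $\Delta$, with no condition on the order or structure of the graph.

The proof adapts a strategy of Harris, Su and Vu [PODC '21] for forest decomposition: cut long paths at load-balanced random positions, and absorb the resulting leftover edges with a small reserve of back-up capacity. Applied to the alternating paths of a Vizing coloring, the cutting lets us spread out the missing colors. This saves enough capacity to finish with two back-up colors.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph with maximum degree $\Delta$. A \emph{total coloring} assigns colors to $V\cup E$ so that adjacent vertices, adjacent edges, and each edge and its endpoints receive different colors. The least possible number of colors is denoted $\chi''(G)$. At least $\Delta+1$ colors are always needed, and $K_{\Delta,\Delta}$ needs $\Delta+2$. Behzad \cite{Beh65} and Vizing \cite{Viz68} conjectured that $\chi''(G)\le\Delta+2$ for every graph.

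This conjecture is known for $\Delta\le5$ (see \cite{Kos96}), for $\Delta\ge 3|V|/4$ \cite{HH93}, and in its fractional form \cite{KR93}. The weaker assertion $\chi''(G)\le\Delta+3$ is called the \emph{Weak Total Coloring Conjecture} \cite{BCFN}. It is the bound that would follow from the List Edge Coloring Conjecture.

For general graphs, a series of works has reduced the excess over $\Delta$. Hind \cite{Hin90} obtained $O(\sqrt\Delta)$, and Hind, Molloy and Reed \cite{HMR98} obtained a polylogarithmic excess. Molloy and Reed \cite{MR98} then proved that $\chi''(G)\le\Delta+10^{26}$ for large $\Delta$, and remarked that their constant could be lowered to about $500$. To our knowledge, this is still the best established general bound. More recently, Dalal, McDonald and Shan \cite{DMS} obtained excess $2\lceil |V|/(\Delta+1)\rceil$, which is small for dense graphs.

\subsection{Summary of Results}

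\begin{theorem}\label{main}
There is a constant $\Delta_0$ such that every simple graph with maximum degree $\Delta\ge\Delta_0$ has a total coloring with $\Delta+3$ colors. Moreover, two of these colors are used only on edges.
\end{theorem}

Table~\ref{tab} compares this with earlier bounds. The theorem is one color short of the Total Coloring Conjecture. It also leaves the weak conjecture open for $\Delta<\Delta_0$, and our $\Delta_0$ is very large.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Excess colors & Range & Source\\ \hline\hline
$O(\sqrt\Delta)$ & all graphs & \cite{Hin90}\\ \hline
$\mathrm{polylog}\,\Delta$ & large $\Delta$ & \cite{HMR98}\\ \hline
$10^{26}$ & large $\Delta$ & \cite{MR98}\\ \hline
$2\lceil |V|/(\Delta+1)\rceil$ & all graphs & \cite{DMS}\\ \hline
$3$ & large $\Delta$ & Theorem~\ref{main}\\ \hline
\end{tabular}
\caption{Upper bounds on $\chi''(G)-\Delta$}\label{tab}
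\end{table}

\subsection{Technical Summary: Cutting and Absorbing}

As in \cite{MR98} and earlier work, we color the edges with $\Delta+1$ \emph{main} colors and then color the vertices with the same colors. A vertex that takes color $c$ must get rid of its $c$-colored edge. We have two \emph{back-up} colors for such edges. Two matchings hold at most $|V|$ edges, so there is no capacity to spare if every vertex sheds an edge.

\paragraph{Cutting Alternating Paths} Each vertex misses one main color, its \emph{hole}. A vertex colored with its hole sheds nothing. To exploit this we need the holes in each neighborhood to be diverse. We also need every color to appear mostly on the inner edges of each almost-clique. Random swaps along alternating paths would achieve both, except that one long path may enter the same almost-clique many times.

Harris, Su and Vu \cite{HSV21}, building on \cite{SV19}, met a similar obstacle in distributed forest decomposition. Their procedure \texttt{CUT} severs long paths at random positions while keeping the load on every vertex small. The removed edges are colored at the end from a reserve. We follow this plan, and combine it with load balancing along a sequence of matchings, in the manner of \cite{RSW98}.

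\paragraph{Turning Holes into Slack} A small random set $Z$ of vertices take their holes as colors. The capacity saved at $Z$ pays for a second set $P$, whose colors are random. Because these colors are random, they relieve every vertex evenly. We can therefore withhold part of the back-up capacity of an independently sampled set $Y$. A nibble argument \cite{Rod85,Kah96} then colors almost all vertices without using this reserve.

\paragraph{Short Augmentations} The remaining vertices are colored by standard means. We use Reed's decomposition into sparse vertices and almost-cliques \cite{Ree98}, repeated colors in neighborhoods \cite{MR02}, and monochromatic non-edges and color exchanges inside almost-cliques \cite{Ree98,ACK19}. The edges shed by these vertices, together with the cut edges, form a leftover graph. As in \cite{HSV21}, slack makes it possible to insert an uncolored edge by a short augmentation. Ours recolor at most six edges and end in $Y$.

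\subsection{Preliminaries}

Every graph of maximum degree $\Delta$ is contained in a $\Delta$-regular graph, so we assume that $G$ is $\Delta$-regular. Inequalities are claimed only for large $\Delta$. We write $N(v)$ for the set of neighbors of $v$, and set $K=\Delta+1$. The main colors are $[K]=\{1,\dots,K\}$, and the back-up colors are $b_1,b_2$. With $\ell=\ln\Delta$, our parameters are
$$
f=\ell^5,\quad \gamma=\ell^{-6},\quad p=\gamma^2/4,\quad \nu=p/4,\quad \eps=\gamma^{20},\quad \delta=\eps^{20},\quad \theta=\eps^{21},\quad r=\theta/\ell .
$$
Let $R=\lceil \ln(1/\delta)/r\rceil$ and $\rho_j=(1-r)^j$. Fix disjoint \emph{blocks} $C_0,\dots,C_{R-1}\subseteq[K]$ with $|C_j|=\lfloor r\rho_j\Delta\rfloor$. Each block has size $\Delta/\ell^{O(1)}$.

\paragraph{Lov\'asz Local Lemma (LLL)} An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $\Delta^{-\omega(1)}$. Suppose each of a family of requirements holds w.v.h.p.\ and depends on $\Delta^{O(1)}$ independent random choices, and each choice affects $\Delta^{O(1)}$ requirements. Then the LLL gives an outcome meeting all of them. This is the only form we use. Outside Section~\ref{sec:cut}, the dependency condition holds because each requirement concerns a ball of constant radius.

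\paragraph{Concentration bounds} Besides the Chernoff and Hoeffding bounds, we use three standard facts.
\begin{itemize}
\item If changing the $i$th of a family of independent variables changes $X$ by at most $c_i$, then $\Pr(|X-\mathbb EX|\ge t)\le2\exp(-2t^2/\sum c_i^2)$ \cite{McD89}.
\item If $X$ is a sum of $N$ indicators with a dependency graph of maximum degree less than $d$, then $\Pr(|X-\mathbb EX|\ge t)\le 2\exp(-2t^2/(dN))$ \cite{Jan04}. In particular, the deviation is at most $\Delta^{2/3}$ w.v.h.p.\ when $N\le fK$ and $d\le\ell^{O(1)}$.
\item Suppose each vertex independently picks one color, and the indicator $X_c$ is an increasing function of the set of vertices picking $c$. Then the $X_c$ are negatively associated, so Chernoff bounds apply to their sum \cite{DR98}.
\end{itemize}

\paragraph{Independent transversals} Haxell's theorem \cite{Hax01} states that if a graph of maximum degree at most $d$ is partitioned into nonempty parts of size at least $2d$, then some independent set meets every part.

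\subsection{Basic Structural Decomposition}

Let $\zeta_v\Delta$ be the number of non-adjacent pairs in $N(v)$. For a vertex $u$ in a set $Q$, let $e_u=|N(u)\setminus Q|$, and let $a_u$ be the number of other vertices of $Q$ not adjacent to $u$. The following version of Reed's decomposition is proved in Appendix~\ref{app}.

\begin{lemma}\label{dec}
There are disjoint vertex sets, called \emph{almost-cliques}, such that every vertex $v$ outside them has $\zeta_v>\eps^{10}\Delta$, and each almost-clique $Q$ has the following properties.
\begin{enumerate}
\item[(Q1)] $Q$ differs from some neighborhood $N(v)$ in at most $\eps^8\Delta$ vertices.
\item[(Q2)] At most $\eps^8\Delta^2$ edges leave $Q$, and $Q$ contains at most $\eps^8\Delta^2$ non-adjacent pairs.
\item[(Q3)] Every $u\in Q$ has $e_u,a_u\le2\eps\Delta$. If $e_u\le\eps\Delta/4$, then $\zeta_u\ge\eps e_u/2$.
\end{enumerate}
\end{lemma}

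Let $\bar a_Q$ be the average of $a_u$ over $Q$, and let $\mu_Q=\lfloor4\bar a_Q\rfloor$. Then $\mu_Q\le12\eps^8\Delta$, and at least three quarters of the vertices $u\in Q$ have $a_u\le\mu_Q$.

\section{Cutting Alternating Paths}\label{sec:cut}

Each vertex has $K$ \emph{ends}: one on each incident edge, and one \emph{dummy} end. An \emph{end-coloring} $\psi$ assigns the main colors bijectively to the ends at each vertex. An edge is \emph{intact} if its two ends have the same color, and \emph{broken} otherwise. The hole $m(v)$ is the color of the dummy end at $v$.

If $v$ lies on an intact edge of color $c$, we call its other endpoint $\psi_c(v)$ the \emph{partner} of the pair $(v,c)$. Thus $\psi_c$ is a partially defined involution. For a set $X$, we write $\psi_c(X)$ for the image of the part of $X$ on which it is defined.

\begin{theorem}\label{cut}
There is an end-coloring with the following properties, for all vertices $v$, colors $c$, blocks $C_j$ and almost-cliques $Q$.
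\begin{enumerate}
\item[(E1)] Every broken edge lies inside an almost-clique, and $Q$ contains at most $\eps^4\Delta$ of them.
\item[(E2)] There are at most $\Delta^{1/10}$ colors $c'$ with $\psi_{c'}(v)$ undefined, and at most $\Delta^{1/10}$ vertices $u\in N(v)$ with $\psi_c(u)$ undefined.
\item[(E3)] At most $f$ vertices of $N(v)$ have hole $c$, and at most $|C_j|+\Delta^{2/3}$ have their hole in $C_j$.
\item[(E4)] All but $\eps^3\Delta$ vertices $u\in Q$ have $\psi_c(u)\in Q$.
\end{enumerate}
\end{theorem}

For a matching $M$ on $[K]$, let $W_M$ be the matrix that averages each matched pair of coordinates. A uniformly random maximum matching contains any given pair with probability at least $1/K$. Hence $\mathbb E\|W_Mx\|^2\le\|x\|^2/2$ whenever $\sum_c x_c=0$. For $T=\lceil7\log_2K\rceil$, we can therefore fix matchings $M_1,\dots,M_T$ such that every entry of $W_{M_1}\cdots W_{M_T}$ is within $K^{-3}$ of $1/K$.

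We start from Vizing's theorem \cite{Viz64}, which gives an end-coloring with no broken edges, and we gradually mark edges as \emph{cut}. An end is \emph{loose} if it is a dummy end or lies on a cut edge. For two colors $c,c'$, the uncut edges with these colors partition $V$ into paths and cycles, which we call \emph{pieces}. To \emph{flip} a piece is to exchange the colors of the $c$-end and the $c'$-end at each of its vertices. Uncut edges stay intact under flips, and each piece has at most two loose ends colored $c$ or $c'$.

A vertex of an almost-clique $Q$ is a \emph{gate} for $\{c,c'\}$ if exactly one of these two ends lies on an edge leaving $Q$. The gate is \emph{cuttable} if the other end is not loose. In that case the other end lies on an uncut edge inside $Q$, the \emph{inner edge} of the gate. Let $L=\lceil\eps^3\Delta/\ell^5\rceil$.

\begin{algorithm}[H]
\caption{\textsc{Cut\_And\_Flip}}\label{alg1}
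\begin{algorithmic}[1]\small
\For{$i=1,\dots,T$, and for all pairs $\{c,c'\}\in M_i$ simultaneously}
\State Along each piece, group the cuttable gates into consecutive runs of $L$, leaving fewer than $L$ over.
\State In each run, choose a gate uniformly at random and cut its inner edge.\label{l:cut}
\State Flip each of the resulting pieces independently with probability $1/2$.\label{l:flip}
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{cut}]
We fix the outcome of each execution of Lines~\ref{l:cut} and~\ref{l:flip} by the LLL. A \emph{test} consists of a set $A$ of ends and a set $\Theta$ of colors. We use three kinds:
\begin{enumerate}
\item[(a)] $A$ is the set of dummy ends at $N(v)$, and $\Theta$ is a single color or a block.
\item[(b)] $A$ is the growing set of loose ends at $N(v)$, and $\Theta$ is a single color.
\item[(c)] $A$ is the set of ends at $Q$ on edges leaving $Q$, and $\Theta$ is a single color.
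\end{enumerate}
Define vectors $\omega_T=\mathbf 1_\Theta$ and $\omega_{i-1}=W_{M_i}\omega_i$. The \emph{value} of the test after iteration $i$ is the sum of $\omega_i(\text{color of }x)$ over $x\in A$. The initial value is at most $|A|(|\Theta|/K+K^{-2})$. The final value counts the ends of $A$ whose color is in $\Theta$.

\emph{Cutting.} Each gate is chosen with probability at most $1/L$, so each edge is cut with probability at most $2/L$. By (Q2), an almost-clique has at most $\eps^8\Delta^2$ gates over all pairs of $M_i$. For a test of kind (b), the entries of $\omega_{i-1}$ sum to one, so new loose ends add at most $2\Delta/L=\ell^{O(1)}$ to its value in expectation. By Chernoff bounds, w.v.h.p.
\begin{itemize}
\item a given almost-clique receives at most $2\eps^5\ell^5\Delta$ cuts;
\item a given vertex receives at most $\Delta^{1/20}$ cuts;
\item a given test of kind (b) gains at most $\Delta^{1/20}$.
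\end{itemize}
A run has only $L$ gates, so the LLL applies. Summing over the iterations gives (E1) and the first part of (E2). After the cuts, each piece has at most $4L$ gates.

\emph{Flipping.} Consider a test with value $X$ before the flips. For a piece $B$ with colors $c,c'$, let $n_B$ count its ends in $A$ with these colors. Let $d_B$ be the absolute difference between the numbers of them colored $c$ and colored $c'$. Then $d_B\le\Gamma$, where $\Gamma=2$ for kinds (a) and (b), and $\Gamma=4L$ for kind (c), since there only gates contribute to the difference.

The new value is $X$ plus a sum of independent symmetric terms $\pm\frac12(\omega_i(c)-\omega_i(c'))d_B$, one for each piece. As $\omega_{i-1}(c)=\frac12(\omega_i(c)+\omega_i(c'))\le1$, the square of such a term is at most $\Gamma\omega_{i-1}(c)n_B$. These bounds sum to at most $\Gamma X$. By Hoeffding's inequality, w.v.h.p.\ the new value is at most $X+\ell\sqrt{\Gamma X}$, so its square root grows by at most $\ell\sqrt\Gamma/2$. A piece affects tests only through its loose ends and gates, so the LLL applies again.

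Over all iterations, the square root of the value grows by $O(\ell^2\sqrt\Gamma)$, plus $T\Delta^{1/40}$ for kind (b). Tests of kind (a) thus end with value $O(\ell^4)$ for a single color, and at most $|C_j|+O(\ell^2\sqrt\Delta)$ for a block. This is (E3). Tests of kind (b) end below $\Delta^{1/10}$, which completes (E2). Tests of kind (c) end with value $O(\eps^8\Delta+\ell^4L)\le\eps^3\Delta/2$. By (Q1) and (E2), $\psi_c$ is undefined on at most $\eps^8\Delta+\Delta^{1/10}$ vertices of $Q$, and (E4) follows.
\end{proof}

We fix this $\psi$ for the rest of the paper; the notation $\psi_c$ and $m$ always refers to it. Let $\cA$ be the family consisting of the almost-cliques and all sets
$$
N(z),\qquad \psi_c(N(z)),\qquad H(z)=\{v:\ \psi_{m(v)}(z)\in N(v)\},
$$
for $z\in V$ and $c\in[K]$. Each has size at most $fK$; for $H(z)$ this follows from (E3).

\section{Turning Holes into Slack}

\subsection{Tentative Colors}

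Each vertex $v$ will have a \emph{tentative color} $t(v)$ for which $\tau(v)=\psi_{t(v)}(v)$ is defined. Two vertices $u,u'$ are \emph{compatible} if they are non-adjacent, $t(u)=t(u')$, and $\tau(u),\tau(u')$ are not adjacent vertices with equal holes.

\begin{lemma}\label{tent}
The tentative colors can be chosen so that, for all $v$ and $j$:
\begin{enumerate}
\item[(T1)] Any color is tentative for at most $f$ vertices of $N(v)$, and $|\tau^{-1}(v)|\le f$.
\item[(T2)] At most $|C_j|+\Delta^{2/3}$ vertices of $N(v)$ have their tentative color in $C_j$.
\item[(T3)] For at least half of the colors $c\in C_j$, the vertex $\psi_c(v)$ exists and has a neighbor $x\ne v$ with $t(x)=c$.
\item[(T4)] If $\zeta_v\ge1/\eps$, then at least $\zeta_v/8$ colors are tentative for a compatible pair in $N(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t(v)$ uniformly among the colors of the intact edges at $v$, and apply the LLL. Properties (T1) and (T2) hold w.v.h.p.\ by (E2) and Chernoff bounds. By (E2), all but $\Delta^{1/10}$ colors satisfy the condition in (T3) with probability at least $0.6$, and these events are negatively associated.

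For (T4), let $\mathcal P_c$ be the set of pairs in $N(v)$ that would be compatible if both picked $c$. By (E3), the condition on holes excludes at most $f\Delta$ pairs for each color. Hence
$$
\sum_c|\mathcal P_c|\ge\zeta_v\Delta(K-2\Delta^{1/10})-f\Delta K\ge0.9\,\zeta_v\Delta K .
$$
With probability at least $1/(3K^2)$, a given pair in $\mathcal P_c$ is exactly the set of vertices of $N(v)$ picking $c$. So the expected number of colors $c$ picked by some pair in $\mathcal P_c$ is at least $\zeta_v/4$. Negative association gives (T4) w.v.h.p.
\end{proof}

\subsection{The Precolored Sets}

We next choose disjoint sets $Z$ and $P$, and put $D=Z\cup P$. We set $\phi(v)=m(v)$ on $Z$ and $\phi(v)=t(v)$ on $P$; these colors never change. A color is \emph{blocked} at $v$ if it appears on $N(v)\cap D$. Let $\pi=\gamma/2+p$.

\begin{proposition}\label{pre}
We can choose $Z$ and $P$ so that $\phi$ is proper on $D$, the map $\tau$ sends $P$ injectively into $Z$, and the following hold for all $v$, $j$ and $Q$.
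\begin{enumerate}
\item[(D1)] Every $A\in\cA$ has $|A\cap D|=\pi|A|\pm\Delta^{2/3}$.
\item[(D2)] At most $\pi|C_j|+2\Delta^{2/3}$ colors of $C_j$ are blocked at $v$.
\item[(D3)] There are at most $(1-\pi)(1-\nu)|C_j|$ colors $c\in C_j$ such that $u=\psi_c(v)$ exists, $u\notin D$, and $c$ is not blocked at $u$.
\item[(D4)] The set $N(v)\cap P$ contains $\sigma_v\ge\max\{0,\eps\zeta_v-1\}$ disjoint monochromatic pairs.
\item[(D5)] The set $Q\setminus D$ contains $\mu_Q$ disjoint non-adjacent pairs.
\end{enumerate}
\end{proposition}

\begin{proof}
Independently, each vertex \emph{bids} its hole with probability $\gamma$, bids its tentative color with probability $\gamma$, and otherwise does not bid. A bid is \emph{clean} if no neighbor bids the same color. By (E3) and (T1), at most $2f$ neighbors could do so.

A vertex with a clean bid for its hole enters $Z$ if it passes an independent coin toss. We bias this coin so that $\Pr(v\in Z)=\gamma/2$ exactly; it passes with probability at least $1/2$.

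A vertex $v$ is \emph{eligible} if it has a clean bid for its tentative color, $\tau(v)\in Z$, and no other vertex of $\tau^{-1}(\tau(v))$ bids its tentative color. Since $t(v)\ne m(\tau(v))$, this has probability between $\frac12\gamma^2(1-10f\gamma)\ge p$ and $\gamma^2=4p$. An eligible vertex enters $P$ if it passes a second coin toss, biased so that $\Pr(v\in P)=p$. This coin passes with probability at least $1/4$.

The first two assertions now hold by construction. Whether $v$ lies in $Z$ or $P$ depends on the choices of $O(f)$ vertices, and each vertex affects $O(f^2)$ such events. So all sums below have dependency degree $O(f^3)$. We check that each property holds w.v.h.p., and then apply the LLL. Property (D1) is immediate, and (D2) follows from (E3) and (T2).

For (D3), every $u=\psi_c(v)$ is outside $D$ with probability $1-\pi$. For the colors in (T3), fix a neighbor $x\neq v$ of $u$ with $t(x)=c$, and note that $\tau(x)\ne u$. Withdrawing a bid of $u$ cannot remove $x$ from $P$. Hence
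$$
\Pr(x\in P,\ u\notin D)\ge(1-2\gamma)p .
$$
If $x\in P$, then $c$ is blocked at $u$. The count in (D3) is thus at most a sum of indicators with mean at most $(1-\pi-0.49p)|C_j|$. This is below the required bound by at least $0.2p|C_j|$.

For (D4), we may assume $\zeta_v\ge1/\eps$. Take one compatible pair $u,u'$ for each color in (T4). The vertices $u,u',\tau(u),\tau(u')$ are distinct, and the four bids needed to put $u,u'$ in $P$ do not conflict with each other. So $\Pr(u,u'\in P)\ge\gamma^4(1-20f\gamma)/64\ge\gamma^4/100$. At least $\gamma^4\zeta_v/1600\ge\eps\zeta_v$ of the pairs land in $P$, except with probability $\exp(-\Omega(\gamma^8\zeta_v/f^3))\le e^{-\ell^2}$.

For (D5), we may assume $\bar a_Q\ge1/4$. By (Q3), a maximal family of disjoint non-adjacent pairs in $Q$ has at least $\bar a_Q/(9\eps)\ge1/(36\eps)$ members. W.v.h.p.\ at least half of them contain no bidder.
\end{proof}

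\subsection{Reserving Back-up Capacity}

We give each vertex a \emph{side} $s(v)\in\{1,2\}$. We call $b_{s(v)}$ the \emph{own color} of $v$, and the other back-up color its \emph{guest color}. Every $v\in P$ will have the same side as $\tau(v)$, and we recolor the edge $v\tau(v)$ with their common own color.

We also choose a set $Y$ of vertices whose guest colors are kept for the final step. A pair $(v,c)$ is \emph{admissible} if $v\notin D$, the color $c$ is not blocked at $v$, and $\psi_c(v)$ exists, lies outside $Y$, and is on the side opposite to $v$. Let $\kappa=(1-\pi)(1-\nu)/2$.

The final step uses the following structure. Given an edge $x_0y_0$ and distinct colors $\alpha,\alpha'$, the \emph{route} through a color $g$ consists of the vertices
\begin{equation}\label{route}
x_1=\psi_g(x_0),\quad x_2=\psi_\alpha(x_1),\qquad y_1=\psi_g(y_0),\quad y_2=\psi_{\alpha'}(y_1),\quad y_3=\psi_\alpha(y_1),
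\end{equation}
which need not be distinct. Each of the five is an injective function of $g$. The route is \emph{open} if all five exist, lie in $Y\setminus(D\cup\{x_0,y_0\})$, and have the same side.

\begin{proposition}\label{sides}
The sides and the set $Y$ can be chosen so that, for all $v,c,j$ and $Q$:
\begin{enumerate}
\item[(S1)] If $v\notin D$, then $v$ is in at least $(1-\theta/4)\kappa|C_j|$ admissible pairs with color in $C_j$.
\item[(S2)] The vertex $v$ is the partner of at most $(1+\theta/4)\kappa|C_j|$ admissible pairs with color in $C_j$.
\item[(S3)] At most $(1+\theta/4)\kappa\Delta$ vertices $u\in N(v)$ have $(u,c)$ admissible.
\item[(S4)] $|Y\cap N(v)|\le2\nu\Delta$ and $|Y\cap Q|\le2\nu\Delta$.
\item[(S5)] Every choice of $x_0,y_0,\alpha,\alpha'$ has at least $\eps\Delta$ open routes. If $x_0,y_0\in Q$, it has at least $\eps\Delta$ open routes inside $Q$.
\end{enumerate}
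\end{proposition}

\begin{proof}
Vertices outside $P$ choose their sides independently and uniformly, and each $v\in P$ copies $\tau(v)$. Each vertex joins $Y$ independently with probability $\nu$. After conditioning on $s(v)$ in (S1) and (S2), all the counts have bounded dependency degree. By the LLL, it suffices to check their means up to an error $O(\Delta^{2/3})$.

A pair that meets the conditions involving $D$ and has a partner is admissible with probability $(1-\nu)/2$. So (S1) follows from (D2) and (E2), and (S3) follows from (D1). Each pair counted in (D3) is on the side opposite to $v$ with probability $1/2$, which gives (S2). Property (S4) is immediate.

For (S5), properties (E2) and (D1) show that all but $6\pi\Delta$ colors $g$ give five vertices that exist and avoid $D\cup\{x_0,y_0\}$. If $x_0,y_0\in Q$, then by (Q3) and (E4) at most $5\eps\Delta$ of these routes leave $Q$. At least $\Delta/2$ routes remain, and each is open with probability at least $(\nu/2)^5\ge4\eps$.
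\end{proof}

\section{Coloring Almost All Vertices}

To \emph{serve} an admissible pair $(v,c)$ is to set $\phi(v)=c$ and recolor the edge $v\psi_c(v)$ with the own color of $v$. This is the guest color of the partner.

\begin{theorem}\label{nib}
We can serve admissible pairs, with distinct vertices and distinct partners, so that $\phi$ remains proper and every $A\in\cA$ has at most $3\delta fK$ uncolored vertices.
\end{theorem}

We proceed in rounds $i=0,\dots,R-1$, where round $i$ uses only the block $C_i$. We maintain a set $U_i$ of live vertices and a set $S_i$ of live \emph{slots}, a slot being a vertex in its role as a partner. Initially $U_0=V\setminus D$ and $S_0=V\setminus Y$. An admissible pair is \emph{live} if its vertex is in $U_i$ and its partner is in $S_i$. A vertex that leaves the live set uncolored is \emph{wasted}.

Let $\theta_i=\theta/4+i\theta/(2R)$. We maintain the following invariants for all $v,c$, all $j\ge i$ and all $A\in\cA$.
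\begin{enumerate}
\item[(I1)] Each $v\notin D$ is in at least $(1-\theta_i)\kappa\rho_i|C_j|$ admissible pairs with color in $C_j$ and partner in $S_i$.
\item[(I2)] Each $v$ is the partner of at most $(1+\theta_i)\kappa\rho_i|C_j|$ admissible pairs with color in $C_j$ and vertex in $U_i$.
\item[(I3)] At most $(1+\theta_i)\kappa\rho_i^2\Delta$ vertices $u\in N(v)$ have $(u,c)$ live.
\item[(I4)] $|A\cap U_i|\le(1+\theta_i)\rho_ifK$, and at most $i\theta r\ell^4fK$ vertices of $A$ have been wasted.
\end{enumerate}
They hold for $i=0$ by Proposition~\ref{sides}. For round $i$, put $d=(1+\theta)\kappa\rho_i^2\Delta$ and $q=(1-\theta)/d$.

\begin{algorithm}[H]
\caption{\textsc{Nibble\_Round}$(i)$}\label{alg2}
\begin{algorithmic}[1]\small
\State Each $v\in U_i$ designates $\lceil(1-\theta)\kappa\rho_i|C_i|\rceil$ of its live pairs with color in $C_i$ as \emph{candidates}.
\State Each candidate draws a uniform label in $[0,1]$. It is \emph{active} if its label is at most $\ell^2/d$.
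\State An active $(v,c)$ \emph{wins} if its label is below that of every candidate $(u,c)$ with $u\in N(v)$.
\State Each winner tosses a coin, biased so that every candidate is \emph{selected} with probability exactly $q$.\label{l:sel}
\State For each $v$, serve one selected pair $(v,c)$ that is the only active pair with its partner, if there is one.
\State The vertex and the slot of each selected pair die.
\State Each live vertex and slot is also killed by an independent coin, biased so that it dies with total probability exactly $r$.\label{l:kill}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{round}
Algorithm~\ref{alg2} is well defined, and it has an outcome that preserves the invariants.
\end{lemma}

\begin{proof}
By (I1) the candidates exist. By (I3) each has at most $d-1$ competitors, so it wins with probability at least
$$
\int_0^{\ell^2/d}(1-x)^{d-1}\,dx\ge\frac{1-e^{-\ell^2}}{d}\ge q .
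$$
Thus Line~\ref{l:sel} is possible. The expected number of selected pairs at a live vertex lies in $[(1-4\theta)r,r]$. At a live slot it is at most $r$, by (I2). So Line~\ref{l:kill} is possible too. The pairs at a vertex have distinct colors, and different colors behave independently. Hence the coin of a vertex in Line~\ref{l:kill} kills it with probability at most $6\theta r$.

\emph{Expectations.} The counts in (I1), (I2) and the first part of (I4) shrink by exactly the factor $1-r$ in expectation. An item in (I3) consists of a vertex $u$ and a slot $w$. They can both die from two different colors or coins, from the single pair joining them, or from two active pairs of the same color. This has probability at most
$$
(2r)^2+q+|C_i|(\ell^2/d)^2\le5r^2 .
$$
So the item survives with probability at most $(1-r)^2(1+5r^2)$.

\emph{Concentration.} Each of these counts concerns at most $fK$ items, and each vertex or slot belongs to at most one item. For a given color, at most $2fK$ candidates can kill one of the items, and w.v.h.p.\ at most $\Delta^{1/10}$ of them are active. Modify the count by ignoring any color for which this bound fails. W.v.h.p.\ this changes nothing, and it changes the mean by $o(1)$.

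The modified count depends on the independent outcomes of at most $K$ colors, each with effect at most $2\Delta^{1/10}$, and on at most $2fK$ coins, each with effect at most one. It is therefore within $\Delta^{2/3}$ of its mean w.v.h.p. All the bounds in the invariants are of size $\Delta/\ell^{O(1)}$, and $\theta_{i+1}-\theta_i\ge20r^2$. So these counts satisfy the invariants for $i+1$ w.v.h.p.

\emph{Waste.} A wasted vertex is killed by its coin, or has an active pair that shares its partner with another active pair. W.v.h.p.\ at most $12\theta rfK$ vertices of $A$ are of the first type.

For a slot $w$, let $X_w$ count the active pairs with partner $w$ and vertex in $A$, provided that $w$ has at least two active pairs; otherwise let $X_w=0$. These variables are independent, and w.v.h.p.\ all are at most $\Delta^{1/10}$. A vertex or slot has at most $2r\ell^2$ active pairs in expectation, so $\mathbb E\sum_wX_w\le4r^2\ell^4fK$. A Chernoff bound for the truncated variables gives $\sum_wX_w\le8r^2\ell^4fK$ w.v.h.p. The waste in this round is thus at most $\theta r\ell^4fK$.

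The LLL now gives the required outcome.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nib}]
Apply Lemma~\ref{round} in every round. The winners for a color form an independent set, the color is not blocked at them, and it is used in only one round. So $\phi$ remains proper. A vertex or slot is used at most once in a round, and then dies. Finally, $\rho_R\le\delta$ and $R\le\ell/r$, so (I4) leaves at most $(2\delta+\theta\ell^5)fK\le3\delta fK$ uncolored vertices in $A$.
\end{proof}

\section{The Leftover Graph}

We first complete the vertex coloring without changing any edge. We then insert the edges that are still in conflict.

\subsection{Vertices Outside the Almost-Cliques}

For a pair $(v,c)$ with partner $w$, define its \emph{reach} to be
$$
N(v)\cup N(w)\cup\psi_c(N(v))\cup\psi_c(N(w))\cup\psi_{m(v)}(N(v)).
$$
This set contains every route (\ref{route}) for $(x_0,y_0,\alpha,\alpha')=(w,v,c,m(v))$. Let $U$ be the set of uncolored vertices outside the almost-cliques.

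\begin{proposition}\label{sparse}
We can extend $\phi$ properly to $U$ so that every pair $(v,\phi(v))$ with $v\in U$ has a partner, and each vertex lies in the reach of at most $\eps^4\Delta$ of these pairs.
\end{proposition}

\begin{proof}
By (D4) and Lemma~\ref{dec}, at least $1+\sigma_v\ge\eps^{11}\Delta$ main colors are absent from $N(v)$ for each $v\in U$. By (E2), we can give $v$ a list of $\Lambda=\lceil\eps^{11}\Delta/2\rceil$ of these colors, all having partners.

Fix a vertex $z$, and count the pairs $(v,c)$ with $v\in U$ whose reach contains $z$. The five parts of the reach contribute at most
$$
K|U\cap N(z)|,\quad \sum_{w\in N(z)}|U\cap N(w)|,\quad \sum_c|U\cap N(\psi_c(z))|,\quad \sum_c|U\cap\psi_c(N(\psi_c(z)))|,\quad K|U\cap H(z)|,
$$
respectively. By Theorem~\ref{nib}, the total is at most $15\delta fK^2$.

Keep each list entry independently with probability $\ell^2/\Lambda$. By Chernoff bounds and the LLL, we can ensure the following.
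\begin{itemize}
\item Each list keeps at least $\ell^2/2$ colors.
\item Each color is kept by at most $\ell^2/4$ neighbors of any vertex. Here the mean is less than one.
\item Each vertex is in the reach of at most $\eps^4\Delta$ kept pairs. Here the mean is $O(\eps^9\ell^7\Delta)$.
\end{itemize}
Haxell's theorem now gives a proper coloring from the kept lists.
\end{proof}

\subsection{Vertices Inside the Almost-Cliques}

\begin{proposition}\label{dense}
We can complete $\phi$ to a proper coloring of $V$ with main colors by coloring or recoloring at most $\eps^4\Delta$ vertices in each almost-clique $Q$, none of them in $D$. For each such vertex $v$, the partner $w$ of $(v,\phi(v))$ exists and lies in $Q$, and $v,w$ are not both in $Y$.
\end{proposition}

\begin{proof}
We process the almost-cliques one at a time. Let $F$ denote the current set of main colors absent from $Q$. A vertex is \emph{touched} once we have changed its color or uncolored it. The procedure below touches at most $5\mu_Q+6\delta fK\le\eps^4\Delta$ vertices of $Q$.

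A color $c$ is \emph{good} for $v\in Q$ if $\psi_c(v)\in Q\setminus Y$ and no neighbor of $v$ outside $Q$ has color $c$. By (Q3), (E2) and (S4), all but $3\nu\Delta$ colors are good for $v$.

Suppose we wish to give one color to a set $X\subseteq Q$, consisting of one uncolored vertex or two non-adjacent uncolored vertices. If some color of $F$ is good for all of $X$, we use it. Otherwise, at least $K-6\nu\Delta$ colors that are good for all of $X$ appear in $Q$. Since $|Q|\le(1+\eps^8)\Delta$, all but $14\nu\Delta$ vertices of $Q$ then carry such a color and are the only vertex of $Q$ to carry it. Call such a vertex $u$ a \emph{donor} if, in addition, it is untouched, lies outside $D\cup Y$, and satisfies $a_u\le\mu_Q$ and $e_u\le\eps\Delta/4$. By (D1), (S4) and (Q2), there are at least $\Delta/2$ donors. Moving the color of a donor to $X$ keeps $\phi$ proper.

We first uncolor the $\mu_Q$ pairs from (D5). We then make each pair monochromatic in this way, leaving any donor uncolored.

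Next we color the uncolored vertices $v\in Q$ one at a time. If $v$ needs a donor, we choose one that can be recolored at once, as follows. For a donor $u$, let $F_u$ be the set of colors of $F$ absent from $N(u)$. The set $Q\cup N(u)$ has $K+a_u$ vertices, including the uncolored vertex $v$. It contains $\mu_Q+\sigma_u$ disjoint monochromatic pairs, by the previous step and (D4). Using (Q3), we get
$$
|F_u|\ge K-(K+a_u-1-\mu_Q-\sigma_u)\ge1+\sigma_u\ge\eps\zeta_u\ge\eps^2e_u/2 .
$$
In particular $F$ is nonempty. We also have $|F_u|\ge|F|-e_u$. Distinguishing whether $|F|\ge2e_u$, we obtain $|F_u|\ge\eps^2|F|/4$.

So there are at least $\eps^2|F|\Delta/8$ pairs $(u,c)$ with $u$ a donor and $c\in F_u$. By (E4), at most $\eps^3|F|\Delta$ of them fail to have $\psi_c(u)\in Q$. Choose a pair that does not fail, give $v$ the color of $u$, and give $u$ the color $c$.
\end{proof}

\subsection{Augmentations}

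Every vertex $v\notin Z$ now lies on an intact edge whose color under $\psi$ is $\phi(v)$. If this edge has not been given a back-up color, it is a \emph{task}, with data
$$
(x_0,y_0,\alpha,\alpha')=(\psi_{\phi(v)}(v),\ v,\ \phi(v),\ m(v)),
$$
and we call $v$ its \emph{owner}. Since $\phi$ is proper, no edge has two owners. Each broken edge $x_0y_0$ is also a task, where $\alpha,\alpha'$ are the colors of its ends at $x_0,y_0$. In both cases $\alpha\ne\alpha'$.

A task is \emph{outer} if it has an owner in $U$, and \emph{inner} otherwise. By (E1) and Proposition~\ref{dense}, each inner task lies inside an almost-clique, and each almost-clique contains at most $2\eps^4\Delta$ inner tasks.

Given an open route for a task, its \emph{augmentation} assigns
$$
x_0y_0\leftarrow g,\qquad x_0x_1\leftarrow\alpha,\qquad y_0y_1\leftarrow\alpha'.
$$
It remains to deal with the displaced edges $x_1x_2$ and $y_1y_2$. They are distinct, and $x_1\ne y_1$. Let $b$ be the common guest color of the route. Exactly one of the following cases applies.
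\begin{itemize}
\item The two edges are disjoint. Both get color $b$.
\item $x_2=y_1$ or $y_2=x_1$, so one of the edges is $x_1y_1$. That edge gets color $g$, and the other gets $b$.
\item $x_2=y_2$. Then $y_1y_2$ gets color $\alpha$, while $x_1x_2$ and $y_1y_3$ get $b$. The last two edges are disjoint, as they are distinct edges of color $\alpha$ under $\psi$.
\end{itemize}
We say that the augmentation \emph{holds} the ends of the edges it recolors, as well as the dummy end of the owner, if there is one. Inspecting the three cases gives the following.

\begin{lemma}\label{aug}
At each vertex, the main colors that an augmentation puts on edges are distinct, and each is the $\psi$-color of an end that it holds at that vertex. It does not put $\alpha$ on an edge at the owner. The edges receiving $b$ form a matching on the vertices of the route.
\end{lemma}

\begin{proposition}\label{select}
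We can choose an open route for every task so that the routes are vertex-disjoint, the augmentations are edge-disjoint, and no augmentation recolors an edge that already has a back-up color.
\end{proposition}

\begin{proof}
Each task has at least $\eps\Delta$ open routes by (S5). For an inner task we use only routes inside its almost-clique. By Proposition~\ref{sparse} and the bound on inner tasks, each vertex is an endpoint of at most $3\eps^4\Delta$ tasks, and lies on routes of at most $3\eps^4\Delta$ tasks. Moreover, at most $\eps^4\Delta$ outer tasks have an endpoint in any given neighborhood.

Discard a route if $x_0x_1$ or $y_0y_1$ is a task or has a back-up color, or if $x_1$ or $y_1$ is an endpoint of an outer task. A vertex has at most two edges with back-up colors, so each task loses $O(\eps^4\Delta)$ routes.

Apart from $x_0y_0$, $x_0x_1$ and $y_0y_1$, every edge recolored by an augmentation is intact, contains $x_1$ or $y_1$, and has both endpoints in $Y\setminus D$. Such an edge has no back-up color, since the edges recolored so far either lie inside $D$ or have an endpoint outside $Y$. By Proposition~\ref{dense}, it is not an inner task. For an undiscarded route, it is not an outer task either. Thus an undiscarded route recolors no task other than its own.

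Two routes of different tasks \emph{conflict} if they share a vertex or their augmentations share an edge. A given vertex lies on at most five routes of any one task, so each route has $O(\eps^4\Delta)$ conflicts of the first type. A conflict that is only of the second type must involve the edge $x_0x_1$ or $y_0y_1$ of our route, used by a task with an endpoint at $x_1$ or $y_1$. There are $O(\eps^4\Delta)$ of these as well. Each task retains at least $\eps\Delta/2$ routes, so Haxell's theorem applies.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{main}]
Carry out the constructions above in order, and perform all the augmentations from Proposition~\ref{select}. Every edge that was never recolored is intact and keeps its color under $\psi$. The vertex coloring $\phi$ is proper and uses only main colors.

Consider the back-up colors at a vertex $v$. Its own color is used at most once: on an edge $u\tau(u)$ with $u\in P$ if $v\in D$, and when $v$ is served otherwise. Its guest color is also used at most once: by a served pair with partner $v$ if $v\notin Y$, and by the unique route through $v$ if $v\in Y$. So $b_1$ and $b_2$ each form a matching.

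Now consider a main color $c$. Exactly one end at $v$ has color $c$ under $\psi$, and at most one augmentation holds it. By Lemma~\ref{aug}, at most one edge at $v$ ends up with color $c$.

Finally, let $c=\phi(v)$. If $v\in Z$, this end is the dummy end, and no augmentation holds it. If $v\notin Z$, the end lies on an edge that had a back-up color before the augmentations, or on the task owned by $v$. In each case, Lemma~\ref{aug} shows that no edge at $v$ has color $c$. We have obtained a total coloring with $K+2=\Delta+3$ colors.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{dec}}\label{app}

Let $\eta=\eps^{10}$, and call $v$ \emph{dense} if $\zeta_v\le\eta\Delta$. For a dense vertex $v$, define
$$
Q(v)=\{u:\ |N(u)\cap N(v)|\ge(1-\eps)\Delta\}.
$$
By regularity, $\Delta+2\zeta_v\Delta\le3\eta\Delta^2$ edges leave $N(v)$. Hence $|Q(v)\setminus N(v)|\le4\eta\Delta$. Each vertex of $N(v)\setminus Q(v)$ has more than $\eps\Delta-1$ non-neighbors in $N(v)$, so there are at most $3\eta\Delta/\eps$ of them. Thus $Q(v)$ and $N(v)$ differ in at most $7\eps^9\Delta$ vertices. This gives (Q1) and (Q2), along with the bounds $e_u,a_u\le2\eps\Delta$.

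A vertex outside $Q(v)$ has at most $(1-\eps+7\eps^9)\Delta$ neighbors in $Q(v)$. So if $u\in Q(v)$ has $e_u\le\eps\Delta/4$, then each of its $e_u$ outside neighbors misses at least $\eps\Delta/2$ vertices of $N(u)\cap Q(v)$. This completes (Q3).

Take the almost-cliques to be a maximal pairwise disjoint family of sets $Q(v)$. Let $v'$ be any dense vertex. Then $Q(v')$ meets some chosen $Q(v)$, so $|N(v)\cap N(v')|\ge\Delta/2$. Put $x=|N(v')\setminus N(v)|$. Since $v'$ is dense, at least $x\Delta/2-\eta\Delta^2$ edges join $N(v)\cap N(v')$ to $N(v')\setminus N(v)$. All these edges leave $N(v)$, so $x\le8\eta\Delta\le\eps\Delta$. Hence $v'\in Q(v)$, and every dense vertex lies in an almost-clique. \qed

\end{document}
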